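# The moduli space of mathematical instantons on $\mathbb P^3$ is not smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n=25$ and for every $n\ge 33$ we construct a rank two instanton bundle $E$ of charge $n$ on $\mathbb P^3_{\mathbb C}$ with $H^2(\mathcal End\,E)\neq0$. This disproves the smoothness conjecture for the moduli space of mathematical instantons, which has been regarded as a theorem since 2014.

## 1. Introduction

A *mathematical instanton of charge $n\geq1$* is a rank two vector bundle $E$ on $\mathbb P^3=\mathbb P^3_{\mathbb C}$ with
$$c_1(E)=0,\qquad c_2(E)=n,\qquad H^0(E)=H^1(E(-2))=0 .$$
These bundles form an open subscheme $\mathcal I(n)$ of the Gieseker–Maruyama moduli scheme. Its tangent space at $[E]$ has dimension
$$h^1(\mathcal End\,E)=8n-3+h^2(\mathcal End\,E).\tag{1}$$
The central conjecture of the subject is that $\mathcal I(n)$ is smooth and irreducible of dimension $8n-3$; see [CTT, Conjecture 1.3].

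### Previous results

The conjecture was proved for $n\le4$ by Barth, Hartshorne, Ellingsrud–Strømme and Le Potier. The case $n=5$ is due to Katsylo–Ottaviani [KO] and Coandă–Tikhomirov–Trautmann [CTT], where the history can be found. Tikhomirov [T1, T2] proved that $\mathcal I(n)$ is irreducible of dimension $8n-3$ for all $n$.

Obstructions were known on the boundary. Perrin [P] found obstructions for a torsion-free sheaf to be a limit of vector bundles, and recovered from them a condition of Ellingsrud and Strømme [ES]. Hauzer and Langer [HL] disproved the extension of the conjecture to framed torsion-free instantons.

For vector bundles, Jardim and Verbitsky [JV] published the statement that the moduli space of framed instanton bundles of rank $r$ and charge $n$ is smooth of dimension $4rn$, and hence that $\mathcal I(n)$ is smooth of dimension $8n-3$. The conjecture has since been quoted as settled, for instance in [JMT].

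### New results

**Theorem A.** *Let $n=25$ or $n\ge33$. There is a mathematical instanton $E$ of charge $n$ with $H^2(\mathcal End\,E)\ne0$. The scheme $\mathcal I(n)$ is singular at $[E]$.*

By (1), the first assertion already disproves the conjecture. Its proof is self-contained. For $n=25$ we also prove the second assertion directly. For $n\geq 33$ the second assertion follows from the first and from Tikhomirov's theorem.

Theorem A contradicts the smoothness theorem of [JV]. I do not analyse the argument of that paper. However, the following much easier result, proved in §8 independently of the main construction, also shows that the theorem of [JV] cannot hold.

**Proposition B.** *For $r\ge4$ and $n>2r$, the moduli space of framed instanton bundles of rank $r$ and charge $n$ is reducible. It has a component of dimension at least $n^2+2rn>4rn$.*

The smoothness of $\mathcal I(n)$ for $6\le n\le24$ and $26\le n\le32$ is not decided here.

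### Method

We start with a line bundle $L$ on the five-fold zero section in the total space of $\mathcal O_{\mathbb P^1}(2)$. Its transition function is $\sqrt{1-4v}$. The restrictions of $L$ and $L^{-1}$ to the successive thickenings give two chains of vector spaces, each with dimensions $1,2,3,4,5$. Gluing the chains at the top gives a monad of charge
$$25=1+2+3+4+5+4+3+2+1 .$$
The gluing requires one $5\times5$ matrix equation, which we solve modulo $13$ and lift by Hensel's lemma. A nonzero linear form on $H^2(\mathcal End\,E)$ is then given by a residue. It exists because the *square* of the transition function is a polynomial of degree one.

The higher charges are obtained by deforming boundary sheaves of the kind studied in [P] to vector bundles, in a way that preserves the residue.

Several classical ideas enter: the complex ADHM equations [ADHM, FJ], the passage from line bundles on spectral curves to matrix polynomials [Hi], the description of nilpotent matrices by chains of linear maps [KP], and the 't Hooft ansatz.

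## 2. Monads and their obstruction spaces

Let $x,y,z,w$ be coordinates on $\mathbb P^3$. Put $R=\mathbb C[x,y]=\bigoplus R_d$ and $\mathbb P^1=\operatorname{Proj}R$.

A *datum* consists of vector spaces $H$ and $W$, of dimensions $n$ and $r$, and maps
$$A,B:H\to H\otimes R_1,\qquad I:W\to H\otimes R_1,\qquad J:H\to W\otimes R_1$$
with $[A,B]+IJ=0$. All maps are extended $R$-linearly. A datum defines a complex
$$H\otimes\mathcal O(-1)\xrightarrow{\ \alpha\ }(H\oplus H\oplus W)\otimes\mathcal O\xrightarrow{\ \beta\ }H\otimes\mathcal O(1),\tag{2}$$
$$\alpha=\begin{pmatrix}A-z\\B-w\\J\end{pmatrix},\qquad \beta=\begin{pmatrix}-(B-w)&A-z&I\end{pmatrix}.$$
The datum is *regular* if $\alpha$ is injective and $\beta$ is surjective at every point. In that case $E=\ker\beta/\operatorname{im}\alpha$ is a vector bundle of rank $r$ with $c_1=0$ and $c_2=n$. It satisfies $H^0(E(-1))=0$ and $H^i(E(-2))=0$ for all $i$.

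If $r=2$ and $n>0$, then $E$ is a mathematical instanton. Indeed, a nonzero section of $E$ would vanish on a nonempty curve $C$. The vanishing of $H^2(E(-2))$ would give $H^1(\mathcal O_C(-2))=0$. Then $\mathcal O_C(-1)$ would be $0$-regular, hence globally generated, which is impossible.

Call a datum *symplectic* if $W=\mathbb C^2$ and $H$ carries a nondegenerate symmetric bilinear form for which
$$A^*=A,\qquad B^*=B,\qquad J=\Omega I^*,\qquad\text{where } \Omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Here $*$ denotes the adjoint, and $\mathbb C^2$ has its standard symmetric form. On $H\oplus H\oplus\mathbb C^2$ put
$$\omega\big((h_1,h_2,c),(h_1',h_2',c')\big)=h_1^*h_2'-h_2^*h_1'+c^T\Omega c' .$$
This form is nondegenerate, and $\omega(\alpha h,\,\cdot\,)=h^*\beta$. So a symplectic datum is regular as soon as $\beta$ is everywhere surjective.

We write $A_1=A\otimes1$ and $A_2=1\otimes A$, and similarly for the other maps. A linear form $\lambda:H\otimes H\otimes R_2\to\mathbb C$ is *balanced* if it vanishes on the four subspaces
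$$(A_1-A_2)(H\otimes H\otimes R_1),\qquad (B_1-B_2)(H\otimes H\otimes R_1),$$
$$I_1(W\otimes H\otimes R_1),\qquad I_2(H\otimes W\otimes R_1).$$

**Lemma 1.** *For a regular datum, $H^2(E\otimes E)^\vee$ is isomorphic to the space of balanced forms.*

*Proof.* The tensor square of (2) is quasi-isomorphic to $E\otimes E$. Its terms are sums of the $\mathcal O(k)$ with $-2\le k\le2$, and these have no higher cohomology. Hence $H^2(E\otimes E)^\vee$ is the space of linear forms $\Lambda$ on $H\otimes H\otimes H^0(\mathcal O_{\mathbb P^3}(2))$ that kill the images of $A_i-z$, $B_i-w$ and $I_i$ for $i=1,2$. Such a $\Lambda$ is determined by its restriction to $H\otimes H\otimes R_2$, and this restriction is balanced.

Conversely, let $\lambda$ be balanced. For $g\in H\otimes H$ and $l\in R_1$, extend it by
$$\Lambda(zlg)=\lambda(lA_1g),\qquad\Lambda(wlg)=\lambda(lB_1g),$$
$$\Lambda(z^2g)=\lambda(A_1^2g),\qquad \Lambda(w^2g)=\lambda(B_1^2g),\qquad \Lambda(zwg)=\lambda(A_1B_1g)=\lambda(B_1A_1g).$$
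The last equality holds because $[A_1,B_1]=-I_1J_1$. By construction $\Lambda$ kills the images of $A_1-z$ and $B_1-w$. For $g\in W\otimes H$ we have
$$\Lambda(zI_1g)=\lambda(A_1I_1g)=\lambda(A_2I_1g)=\lambda(I_1A_2g)=0,$$
and likewise $\Lambda(wI_1g)=0$. So $\Lambda$ kills the image of $I_1$.

Finally, the definition of $\Lambda$ is unchanged when the index $1$ is replaced by $2$. For example, $\lambda(A_1B_1g)=\lambda(A_2B_1g)=\lambda(B_2A_2g)$. So the same conclusions hold for $i=2$. ∎

In rank two, $E\otimes E\cong\mathcal End\,E$. We therefore look for a regular datum with $r=2$ that has a nonzero balanced form.

## 3. Two chains of vector spaces

Let $t$ be a variable of degree $2$, and put
$$K=\mathbb C[x^{\pm1},y^{\pm1},t],\qquad K_x=\mathbb C[x^{\pm1},y,t],\qquad K_y=\mathbb C[x,y^{\pm1},t],\qquad v=\frac t{xy}.$$
These rings are also bigraded, with $x,y,t$ of bidegrees $(1,0),(0,1),(1,1)$. Set
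$$\varphi=\sqrt{1-4v}\equiv1-2v-2v^2-4v^3-10v^4\pmod{v^5}.$$
For $0\le m\le5$ define
$$N_m^\pm=\{h=(h_x,h_y)\in K_x/t^m\times K_y/t^m\ :\ h_x=\varphi^{\pm1}h_y\ \text{ in }K/t^m\}.$$
This is the graded module of sections of a rank $m$ vector bundle $\mathcal N_m^\pm$ on $\mathbb P^1$. We have $\mathcal N_1^\pm=\mathcal O$. Reduction modulo $t^m$, denoted $\pi$, and multiplication by $t$, denoted $\iota$, give exact sequences
$$0\to\mathcal O(-2m)\to\mathcal N^\pm_{m+1}\xrightarrow{\pi}\mathcal N^\pm_m\to0,\qquad
0\to\mathcal N^\pm_m(-2)\xrightarrow{\iota}\mathcal N^\pm_{m+1}\to\mathcal O\to0.\tag{3}$$
Both $\pi\iota$ and $\iota\pi$ are multiplication by $t$. We write $\bar h\in R$ for the reduction of $h$ modulo $t$.

**Lemma 2.** $\mathcal N_m^\pm\cong\mathcal O(1-m)^{\oplus m}$.

*Proof.* By (3) the degree is $m(1-m)$. So it suffices to show that $N_m^\pm$ vanishes in degree $m-2$. Exchanging $x$ and $y$ exchanges the two signs, so we treat $N_m^+$.

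An element of bidegree $(i,j)$, with $i+j=m-2$, has the form $x^iy^j(F(v),G(v))$. Here $\deg F\le j$, $\deg G\le i$ and $F\equiv\varphi G\pmod{v^m}$. If $i<0$ or $j<0$, one component vanishes, and hence so does the other.

Otherwise, differentiating $j+1$ times gives $(\varphi G)^{(j+1)}\equiv0\pmod {v^{i+1}}$. Write $G=\sum_{k=0}^ig_k(1-4v)^k$. Then
$$(\varphi G)^{(j+1)}=(1-4v)^{-j-1/2}\sum_{k=0}^i\gamma_kg_k(1-4v)^k,$$
with all constants $\gamma_k$ nonzero. The sum has degree at most $i$ and is divisible by $v^{i+1}$. So $G=0$. ∎

Let $H_m^\pm$ be the degree $m-1$ part of $N_m^\pm$. It has dimension $m$, and $N_m^\pm=H_m^\pm\otimes R$. Thus $\pi$ and $\iota$ become matrices of linear forms:
$$\pi:H^\pm_{m+1}\to H_m^\pm\otimes R_1,\qquad \iota:H_m^\pm\to H^\pm_{m+1}\otimes R_1 .$$

For $h\in N_m^-$ and $h'\in N_m^+$, let $\langle h,h'\rangle\in R$ be the coefficient of $t^{m-1}$ in $h_xh'_x=h_yh'_y$. This pairing is perfect on each chart of $\mathbb P^1$, so it identifies $H_m^-$ with $(H_m^+)^\vee$. The maps $\pi$ and $\iota$ are adjoint to each other.

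The space $H_5^+$ has the basis $u_i=x^iy^{4-i}(e_i,\tilde e_i)$, $0\le i\le4$, given by the following table. In each row $e_i\equiv\varphi\tilde e_i\pmod{v^5}$.

| $i$ | $e_i(v)$ | $\tilde e_i(v)$ |
|---|---|---|
| 0 | $v^4+\frac25v^3+\frac15v^2+\frac15v-\frac1{10}$ | $-\frac1{10}$ |
| 1 | $v^3+3v^2-\frac92v+1$ | $1-\frac52v$ |
| 2 | $v^2-v+\frac15$ | $\frac15(1-3v+v^2)$ |
| 3 | $v-\frac27$ | $\frac17(-2+3v+2v^2+2v^3)$ |
| 4 | $1$ | $1+2v+6v^2+20v^3+70v^4$ |

Let $X$ be the matrix of multiplication by $t$ in this basis. Expanding $ve_i$ modulo $v^5$ gives
$$Xu_i=x^2u_{i-1}+d_i\,xy\,u_i+c_{i+1}\,y^2u_{i+1}\qquad(u_{-1}=u_5=0),\tag{4}$$
$$(d_0,\dots,d_4)=\left(\tfrac25,\tfrac{13}5,-4,\tfrac57,\tfrac27\right),\qquad (c_1,\dots,c_4)=\left(\tfrac1{25},-\tfrac{25}2,\tfrac7{10},\tfrac1{245}\right).\tag{5}$$
In the dual basis of $H_5^-$, multiplication by $t$ has matrix $X^T$.

## 4. The gluing equation

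**Proposition 3.** *There are an invertible symmetric $5\times5$ matrix $\tau$ and vectors $f_1,f_2\in H_5^+\otimes R_1$ such that*
$$X\tau-\tau X^T=f_1f_2^T-f_2f_1^T,\tag{6}$$
*and such that the binary quintics $\bar f_1,\bar f_2$ have no common zero on $\mathbb P^1$.*

*Proof.* **Step 1: reduction to three equations.** This step is valid for any matrix of the form (4) with $c_1c_4(c_3-c_2)\ne0$.

We take $\tau_{ik}=0$ when $i+k$ is odd. We also take $f_1=xp+yq$ and $f_2=xq'+yp'$, with $p,p'\in\operatorname{span}(u_0,u_2,u_4)$ and $q,q'\in\operatorname{span}(u_1,u_3)$. With out-of-range entries read as zero, (6) consists of the sixteen equations
$$\begin{aligned}
\tau_{i+1,k}-\tau_{i,k+1}&=p_iq'_k&&(i\text{ even},\ k\text{ odd}),\\
c_k\tau_{i,k-1}-c_i\tau_{i-1,k}&=p'_iq_k&&(i\text{ even},\ k\text{ odd}),\\
(d_i-d_k)\tau_{ik}&=p_ip'_k-p_kp'_i&&(i<k\text{ even}),\\
(d_1-d_3)\tau_{13}&=q_1q'_3-q_3q'_1 .
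\end{aligned}$$
Introduce unknowns $a,b,\mu$, and set
$$P=1+(d_0-d_2)a,\qquad S=1-(d_2-d_4)b,\qquad Q=(c_1-c_2)a-c_2Pb,$$
$$U=\frac{(c_4-c_3)b-c_3Sa}{c_4},\qquad\theta=\frac{c_3(a+b)}{c_3-c_2}.$$
Take
$$\begin{aligned}
f_1&=x(\mu Pu_0+u_2+u_4)+y(\mu Qu_1+c_3a\,u_3),\\
f_2&=x(bu_1+Uu_3)+y(\mu u_0+u_2+Su_4),
\end{aligned}\tag{7}$$
$$\tau=\begin{pmatrix}
\mu^2Q/c_1&0&\mu a&0&\theta-\mu PU\\
0&\mu(a+Pb)&0&\theta&0\\
\mu a&0&\theta-b&0&-b\\
0&\theta&0&U-b&0\\
\theta-\mu PU&0&-b&0&-U
\end{pmatrix}.$$
Thirteen of the equations now hold identically. The other three are
$$\begin{aligned}
(c_1-c_4)\theta&=\mu(c_1PU+SQ),\\
(d_1-d_3)\theta&=\mu QU-c_3ab,\\
(d_0-d_4)(\theta-\mu PU)&=\mu(PS-1).
\end{aligned}\tag{8}$$

**Step 2: a solution.** With the values (5),
$$P=1+\tfrac{22}5a,\quad S=1+\tfrac{30}7b,\quad Q=\tfrac{627a+625Pb}{50},\quad U=-\tfrac{341b+343Sa}2,\quad\theta=\tfrac{7(a+b)}{132}.$$
Up to nonzero constant factors, the equations (8) are $\Phi_1=\Phi_2=\Phi_3=0$, where
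$$\begin{aligned}
\Phi_1&=21\mu(PU+25SQ)-(a+b),\\
\Phi_2&=10\mu QU-(a+b+7ab),\\
\Phi_3&=33\mu\big(4PU+35(PS-1)\big)-7(a+b).
\end{aligned}$$
All denominators are prime to $13$. Modulo $13$,
$$P\equiv1+7a,\qquad S\equiv1+8b,\qquad Q\equiv5a+6Pb,\qquad U\equiv5b+4Sa.$$
At $(a,b,\mu)=(3,4,6)$ this gives $(P,S,Q,U,\theta)\equiv(9,7,10,0,5)$, and $\Phi_1\equiv\Phi_2\equiv\Phi_3\equiv0$. The Jacobian matrix at this point is
$$\frac{\partial(\Phi_1,\Phi_2,\Phi_3)}{\partial(a,b,\mu)}\equiv\begin{pmatrix}0&2&12\\1&11&0\\11&1&6\end{pmatrix},$$
with determinant $\equiv4$. By Hensel's lemma the point lifts to a solution $(a,b,\mu)\in\mathbb Z_{13}^3$ with invertible Jacobian. Fix a field embedding $\mathbb Q_{13}\hookrightarrow\mathbb C$. We obtain a complex solution of (6). Since the solution of (8) is isolated, its coordinates are algebraic numbers.

**Step 3: nondegeneracy.** Modulo $13$,
$$\tau\equiv\begin{pmatrix}4&0&5&0&5\\0&0&0&5&0\\5&0&1&0&9\\0&5&0&9&0\\5&0&9&0&0\end{pmatrix},\qquad\det\tau\equiv10,\tag{9}$$
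so $\tau$ is invertible. Also
$$f_1\equiv x(2u_0+u_2+u_4)+y(8u_1+6u_3),\qquad f_2\equiv4xu_1+y(6u_0+u_2+7u_4).$$
Since $(e_0(0),\dots,e_4(0))\equiv(9,1,8,9,1)$, we get
$$\bar f_1\equiv x^3(x^2-3y^2),\qquad\bar f_2\equiv y(7x^4-x^2y^2+2y^4).$$
The zeros of the first form have $y\neq0$, and either $x=0$ or $x^2=3y^2$. There the second form equals $2y^5$ or $10y^5$ respectively. So the resultant of $\bar f_1$ and $\bar f_2$ is a unit of $\mathbb Z_{13}$. ∎

We fix this solution from now on.

## 5. An obstructed instanton of charge 25

### The bundle

Identify $H_5^-=(H_5^+)^\vee$ with $H_5^+$ by means of $\tau$, and call the resulting space $H_5$. Put
$$H=H_1^-\oplus H_2^-\oplus H_3^-\oplus H_4^-\oplus H_5\oplus H_4^+\oplus H_3^+\oplus H_2^+\oplus H_1^+ .$$
This space has dimension $25$. We say that the nine summands have *levels* $1,\dots,9$, from left to right. The pairings $\langle\ ,\ \rangle$ define a nondegenerate symmetric form on $H$ that pairs level $m$ with level $10-m$. On $H_5=H_5^+$ its matrix is $\tau^{-1}$.

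Define $A$, which lowers the level by one, and $B$, which raises it by one:

- $A$ is $\pi$ on $H_m^-$ for $m\le5$, and $\iota$ on $H_m^+$ for $m\le4$.
- $B$ is $\iota$ on $H_m^-$ for $m\le4$, and $\pi$ on $H_m^+$ for $m\le5$.

Both are self-adjoint. Let $I=(f_1,f_2):\mathbb C^2\to H_5\otimes R_1$ and $J=\Omega I^*$.

**Proposition 4.** *This is a regular symplectic datum. It therefore defines a mathematical instanton $E$ of charge $25$.*

*Proof.* On each level other than $5$, both $AB$ and $BA$ are multiplication by $t$, and $IJ=0$. On level $5$,
$$AB=X,\qquad BA=\tau X^T\tau^{-1},\qquad IJ=-(f_1f_2^T-f_2f_1^T)\tau^{-1}.$$
So $[A,B]+IJ=0$ by (6).

It remains to show that $\beta$ is surjective at every point. The operators $A$ and $B$ are nilpotent. If $(z,w)\neq(0,0)$, then $A-z$ or $B-w$ is invertible.

Suppose $z=w=0$, so that $(x,y)\neq(0,0)$. Since $\pi$ is surjective on fibres, the image of $A$ contains levels $1$ to $4$, and the image of $B$ contains levels $6$ to $9$. By (3), the image of $A$ in level $5$ is the kernel of reduction modulo $t$. This is a hyperplane. It does not contain both $f_1$ and $f_2$, because $\bar f_1$ and $\bar f_2$ have no common zero. ∎

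### The residue

For $g\in K/t^5$, let $\operatorname{Res}g$ be the coefficient of $t^4x^{-1}y^{-1}$ in $g$. We use only two facts:
$$\operatorname{Res}\text{ vanishes on }K_x\text{ and on }K_y,\qquad\qquad y\varphi^2=y-4t/x\in K_x.\tag{10}$$
For the rest of this section and in §6, write $N_m=N_m^-$. Its elements satisfy $h_y\equiv\varphi h_x\pmod {t^m}$. Tensor products of these modules are over $R$, and an outer subscript denotes degree.

For $h\in N_m$ and $h'\in N_{5-m}$, with $1\le m\le4$, define
$$\lambda(h\otimes h')=\operatorname{Res}\,(y\,\varphi\,h_x\,h'_y).\tag{11}$$
Here $h_x$ and $h_y'$ are arbitrary lifts to $K_x$ and $K_y$. The value does not depend on the lifts, by (10):

- Adding $t^mg$ to $h_x$, with $g\in K_x$, changes it by $\operatorname{Res}(y\varphi^2t^mg\,h'_x)=0$.
- Adding $t^{5-m}g$ to $h'_y$, with $g\in K_y$, changes it by $\operatorname{Res}(y\,t^{5-m}g\,h_y)=0$.

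So (11) defines a linear form on each space
$$(N_m\otimes N_{5-m})_5=H_m^-\otimes H_{5-m}^-\otimes R_2 .$$
Extend it by zero to the other summands of $H\otimes H\otimes R_2$.

**Proposition 5.** *The form $\lambda$ is balanced and nonzero. Hence $H^2(\mathcal End\,E)\ne0$.*

*Proof.* Consider any form supported on pairs of levels with sum $5$. It kills the images of $I_1$ and $I_2$, because $I$ takes values in level $5$. So it is balanced exactly when
$$\lambda(\pi h\otimes h')=\lambda(h\otimes\pi h')\quad\text{on }(N_m\otimes N_{6-m})_5,\quad1\le m\le5,\tag{$\mathrm A_m$}$$
$$\lambda(\iota h\otimes h')=\lambda(h\otimes\iota h')\quad\text{on }(N_m\otimes N_{4-m})_3,\quad1\le m\le3.\tag{$\mathrm B_m$}$$
For the form (11), conditions $(\mathrm B_1),(\mathrm B_2),(\mathrm B_3)$ and $(\mathrm A_2),(\mathrm A_3),(\mathrm A_4)$ are immediate: use the same lifts on both sides.

In $(\mathrm A_1)$ the left side is zero, since $N_0=0$. As $h'\in N_5$, the right side is $\operatorname{Res}(y\varphi^2h_xh'_x)=0$.

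In $(\mathrm A_5)$ the right side is zero. As $h\in N_5$, the left side is $\operatorname{Res}(y\,h_yh'_y)=0$.

Finally, take
$$h=x^3y^2\,(1,\ 1-2v-2v^2-4v^3)\in N_4,\qquad h'=1\in N_1 .$$
Then $\lambda(h\otimes h')=\operatorname{Res}(x^3y^3\varphi)$. This is the coefficient of $v^4$ in $\varphi$, namely $-10$. ∎

## 6. The point $[E]$ is singular

This section shows directly that $[E]$ is not a smooth point of some component of excess dimension.

**Proposition 6.** *The scheme $\mathcal I(25)$ is singular at $[E]$.*

*Proof.* Replace $\varphi$ by $\varphi+\eta v^4$, for small $\eta\in\mathbb C$. The modules $N_m^\pm$ with $m\le4$ do not change, and Lemma 2 remains true by semicontinuity. The bigraded basis $u_i$ deforms holomorphically. After rescaling it, $X$ keeps the form (4).

The Jacobian of (8) is invertible, so our solution of (6) deforms too. The other conditions in Proposition 3 are open. We obtain a holomorphic family of instantons $E_\eta$ with $E_0=E$. We claim that
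$$h^2(\mathcal End\,E_\eta)<h^2(\mathcal End\,E)\qquad\text{for small }\eta\neq0 .$$
By (1), the dimension of the tangent space is then not locally constant at $[E]$, which proves the proposition.

The space of balanced forms is graded by the sum of the two levels. The part with sum $5$ is defined by $(\mathrm A_m)$ and $(\mathrm B_m)$, and is further graded by bidegree. Each piece has upper semicontinuous dimension in $\eta$. The form (11) is supported in level sum $5$ and bidegree $(3,2)$. It suffices to show that this piece vanishes for $\eta\ne0$.

Let $V_\eta$ be the space of forms with this support that satisfy all the conditions except possibly $(\mathrm A_5)$. We first show that $\dim V_\eta\le1$. For $\nu\in V_\eta$, let $\nu_m$ be its restriction to $(N_m\otimes N_{5-m})_5$.

By $(\mathrm A_1)$, the form $\nu_1$ factors through the cokernel of $\pi:(N_5)_5\to(N_4)_5$. By (3) and Lemma 2, this cokernel is $H^1(\mathcal O_{\mathbb P^1}(-3))$, with basis $t^4/(x^2y)$ and $t^4/(xy^2)$. Only the second vector has bidegree $(3,2)$. So $\nu_1$ lies in a space of dimension one.

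Next suppose $\nu_m=0$, where $1\le m\le3$. By $(\mathrm B_m)$ and $(\mathrm A_{m+1})$, the form $\nu_{m+1}$ vanishes on the images of $\iota\otimes1$ and $1\otimes\pi$. These two images span $(N_{m+1}\otimes N_{4-m})_5$. Indeed, by (3) the quotient by the first image embeds in $(N_{4-m})_5$, and both maps in
$$(N_{m+1}\otimes N_{5-m})_5\longrightarrow(N_{5-m})_5\longrightarrow(N_{4-m})_5$$
are surjective. The surjectivity holds because the corresponding kernel sheaves, $\mathcal O^{\oplus m(5-m)}$ and $\mathcal O(2m-3)$, have no $H^1$. Hence $\nu_{m+1}=0$. This proves $\dim V_\eta\le1$.

Now consider
$$\lambda_\eta(h\otimes h')=\operatorname{Res}\big(y(\varphi-\eta v^4)h_xh'_y\big).$$
It is well defined, because the new term depends only on $\bar h$ and $\bar h'$. Since $(\varphi-\eta v^4)(\varphi+\eta v^4)\equiv\varphi^2\pmod{v^5}$, the proof of Proposition 5 shows that $\lambda_\eta\in V_\eta$. But for $h\in(N_5)_5$,
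$$\lambda_\eta(\pi h\otimes1)=\operatorname{Res}\big(y(1-2\eta v^4)h_y\big)=-2\eta\cdot\big(\text{coefficient of }x^3y^2\text{ in }\bar h\big).$$
The map $(N_5)_5\to R_5$ is surjective, by (3) and Lemma 2. So for $\eta\neq0$ the form $\lambda_\eta$ spans $V_\eta$ and violates $(\mathrm A_5)$. The piece in question is therefore zero. ∎

## 7. Every charge $n\ge33$

We return to the datum of §5. Write $H^{\ge m}$ for the sum of the levels $\ge m$.

### A special line

**Lemma 7.** *There are $\kappa,\varepsilon\in\mathbb C^*$, $Y\in H^{\ge5}\otimes R_1$ and $Y'\in H^{\ge6}\otimes R_1$ with the following property. Put $j=(-\varepsilon y,\,x)^T$ and $s=(Y,Y',j)$. At every point of the line $\ell=\{z=\kappa x,\ w=y\}$ we have $\beta s=0$ and $s\notin\operatorname{im}\alpha$.*

*Proof.* **Step 1: a local computation.** On the chart $x=1$, identify $\mathcal N_5^+$ with $\mathbb C[y,t]/t^5$ by $h\mapsto h_x$. Then $v=t/y$, and $u_i=y^{4-i}e_i(v)$ takes the value $t^{4-i}$ at $y=0$. By (7),
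$$f_1=1+y^2F_2+y^4F_4,\qquad f_2=yF_1+y^3F_3+y^5F_5,$$
where the $F_i$ are the following polynomials in $v$:
$$F_1=S+Ue_3,\quad F_2=e_2+c_3ae_3,\quad F_3=e_2+be_1,\quad F_4=\mu(Pe_0+Qe_1),\quad F_5=\mu e_0.$$
Modulo $13$ we have $F_1\equiv7$, $F_2\equiv v^2+5v+10$ and $F_3\equiv4v^3+7v+12$. Hence
$$F_3-F_1F_2\equiv4v^3+6v^2+11v+7 .$$
This cubic has the simple root $v=4$. Lift it to a root $\kappa\in\mathbb Z_{13}$ of $F_3-F_1F_2$. Put $\varepsilon=F_1(\kappa)\equiv7$ and $F=F_5-\varepsilon F_4$. From $e_0(4)\equiv6$ and $e_1(4)\equiv4$ we get $F(\kappa)\equiv1$. Define
$$\xi=\frac{F_1-\varepsilon}{v-\kappa}+y^2\,\frac{F_3-\varepsilon F_2}{v-\kappa}+y^4\,\frac{F-F(\kappa)\kappa^{-5}v^5}{v-\kappa}.$$
The three fractions are polynomials in $v$, of degrees at most $0$, $2$ and $4$. So $\xi\in\mathbb C[y,t]/t^5$, and
$$(X-\kappa y)\xi=y(v-\kappa)\xi=f_2-\varepsilon yf_1=Ij.\tag{12}$$
Its value at $y=0$ is
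$$\xi(0)=-F(\kappa)\kappa^{-5}u_0+bu_2+Uu_4\equiv9u_0+4u_2\pmod{13}.\tag{13}$$

**Step 2: existence of $s$.** On $\ell\cong\mathbb P^1$, the monad has the subcomplex
$$H^{\ge6}\otimes\mathcal O(-1)\xrightarrow{\ \alpha\ }(H^{\ge5}\oplus H^{\ge6})\otimes\mathcal O\xrightarrow{\ \beta\ }H^{\ge5}\otimes\mathcal O(1).\tag{14}$$
Where $y\ne0$, the operator $B-y$ is invertible on $H^{\ge5}$ and on $H^{\ge6}$, so (14) is a short exact sequence there. The middle cohomology of (14) is thus a torsion subsheaf of the vector bundle $\operatorname{coker}\alpha$, and so it vanishes. Since $H^1(\mathcal O(-1))=0$, a global section of the last term lifts to the middle term as soon as it lifts near $y=0$.

By (12), the section $-Ij$ has the local lift $(\kappa\xi,-B\xi)$:
$$-(B-y)\kappa\xi-(A-\kappa)B\xi=-(X-\kappa y)\xi=-Ij .$$
Let $(Y,Y')$ be a global lift. Then $\beta s=0$ on $\ell$.

**Step 3: $s$ is nowhere in the image of $\alpha$.** Suppose $s=\alpha h$ at a point with $y\ne0$. Then $(B-y)h\in H^{\ge6}$, so $h\in H^{\ge6}$. This gives $j=Jh=0$, a contradiction.

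At $(x,y)=(1,0)$, the vector $s$ differs from $(\kappa\xi,-B\xi,j)$ by an element of $\operatorname{im}\alpha$. So suppose that $(A-\kappa)h=\kappa\xi$ and $Bh=-B\xi$ at this point. The first equation gives
$$h=-\xi-\kappa^{-1}A\xi-\kappa^{-2}A^2\xi-\cdots .$$
The level $5$ part of the second equation then gives $BA\xi=0$, that is, $X^T\tau^{-1}\xi=0$. By (4), the kernel of $X(1,0)^T$ is spanned by the last vector of the dual basis. So $\xi(0)$ is proportional to the last column of $\tau$.

By (13) and (9), these two vectors reduce modulo $13$ to $(9,0,4,0,0)$ and $(5,0,9,0,0)$. They are independent, because $81-20\not\equiv0$. This is a contradiction. ∎

### Adding lines

For $\zeta\in\mathbb C^*$, let $D_\zeta$ act on level $m$ by $\zeta^{m-5}$. Then
$$D_\zeta AD_\zeta^{-1}=\zeta^{-1}A,\qquad D_\zeta BD_\zeta^{-1}=\zeta B,\qquad D_\zeta I=I,\qquad JD_\zeta=J .$$
Put $Y_\zeta=\zeta D_\zeta Y$ and $Y'_\zeta=\zeta^{-1}D_\zeta Y'$. Then $s_\zeta=(Y_\zeta,Y_\zeta',j)$ has the property of Lemma 7 on the line
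$$\ell_\zeta=\{z=\kappa\zeta x,\ w=\zeta^{-1}y\}.$$
These lines are pairwise disjoint.

The vector $Y_\zeta$ involves only the powers $\zeta^1,\dots,\zeta^5$, and $Y_\zeta'$ involves only $\zeta^0,\dots,\zeta^3$. In $Y_\zeta Y_\zeta'^*-Y'_\zeta Y_\zeta^*$ the coefficient of $\zeta^8$ vanishes, because level $9$ has dimension one. So only $\zeta^1,\dots,\zeta^7$ occur, and for every $M\ge8$,
$$\sum_{\zeta^M=1}\big(Y_\zeta Y_\zeta'^*-Y_\zeta'Y_\zeta^*\big)=0.\tag{15}$$

Fix $M\geq 8$. Give $\mathbb C^M$ an orthonormal basis indexed by the $M$-th roots of unity. Let $\mathbf Y,\mathbf Y',\mathbf j$ be the matrices whose $\zeta$-th columns are $Y_\zeta,Y'_\zeta,j$. Put $Z=\operatorname{diag}(\kappa\zeta x)$ and $Z'=\operatorname{diag}(\zeta^{-1}y)$. For $\rho\in\mathbb C$, define on $\tilde H=H\oplus\mathbb C^M$
$$\tilde A=\begin{pmatrix}A&\rho\mathbf Y\\\mathbf Y^*&Z\end{pmatrix},\quad
\tilde B=\begin{pmatrix}B&\rho\mathbf Y'\\\mathbf Y'^*&Z'\end{pmatrix},\quad
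\tilde I=\begin{pmatrix}I\\\mathbf j^T\Omega\end{pmatrix},\quad
\tilde J=\begin{pmatrix}J&\rho\,\mathbf j\end{pmatrix}.$$

**Proposition 8.** *For small $\rho\neq0$, this is a regular datum with a nonzero balanced form.*

*Proof.* **The equation.** We check the four blocks of $[\tilde A,\tilde B]+\tilde I\tilde J$.

- The upper left block vanishes by (15).
- The $\zeta$-th column of the upper right block is $\rho\,(\beta s_\zeta)|_{\ell_\zeta}=0$.
- The $\zeta$-th row of the lower left block is minus the adjoint of $(\beta s_\zeta)|_{\ell_\zeta}$, so it vanishes.
- The lower right block is $\rho(\mathbf Y^*\mathbf Y'-\mathbf Y'^*\mathbf Y+\mathbf j^T\Omega\,\mathbf j)$. It vanishes because $H^{\ge5}$ is orthogonal to $H^{\ge6}$ and $j^T\Omega j=0$.

**Regularity.** For $\rho\neq0$, conjugation by $\operatorname{diag}(1,\sqrt\rho)$ makes the datum symplectic. So it suffices to show that $\tilde\beta$ is everywhere surjective. This condition is open in $\rho$, and we check it at $\rho=0$.

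Suppose a covector $(h^*,(n_\zeta))$ kills the image of $\tilde\beta$ at some point. The columns indexed by $\mathbb C^M$ show that $n_\zeta=0$ unless the point lies on $\ell_\zeta$. In particular, at most one $n_\zeta$ is nonzero. The remaining columns give
$$\omega\Big(\alpha h+\sum n_\zeta s_\zeta,\ \cdot\ \Big)=0 .$$
Since $s_\zeta\notin\operatorname{im}\alpha$ on $\ell_\zeta$, all the $n_\zeta$ vanish. Then $h=0$, because $\alpha$ is injective.

**The balanced form.** Pull $\lambda$ back by the projection $\tilde H\to H$ in each factor. The form $\lambda$ depends only on the components of levels $\le4$. The maps $\mathbf Y$, $\mathbf Y'$ and $\tilde I$ have no components in those levels. So the pullback is balanced for the new datum, and it is nonzero. ∎

At $\rho=0$, the cohomology of this monad is the kernel of a surjection $E\to\bigoplus_\zeta\mathcal O_{\ell_\zeta}(1)$. The target is a theta-characteristic twisted by $\mathcal O(2)$, so this is a boundary sheaf of the type studied in [P].

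**Proof of Theorem A.** Propositions 4, 5 and 6 give the case $n=25$. For $n\ge33$, take $M=n-25$. Proposition 8 and Lemma 1 give a mathematical instanton of charge $n$ with $H^2(\mathcal End)\ne0$. By (1), the tangent space of $\mathcal I(n)$ at this point has dimension greater than $8n-3$. Since $\dim\mathcal I(n)=8n-3$ by [T1, T2], the point is singular. ∎

## 8. Higher rank

Adding trivial summands to the bundles of Theorem A gives instanton bundles with $H^2(\mathcal End)\neq0$ in every rank $r\ge2$. From rank four on, irreducibility fails as well.

**Proof of Proposition B.** By [FJ, Main Theorem], instanton bundles framed along the line $x=y=0$ correspond bijectively to $GL(H)$-orbits of regular data.

Write $W=W_1\oplus W_2$ with $\dim W_1=2$, so that $\dim W_2\ge2$. Take $A=0$ and let $B$ be arbitrary. Let $I$ vanish on $W_2$, and let $J$ take values in $W_2\otimes R_1$. Then $[A,B]+IJ=0$. These data form a vector space of dimension $2n^2+2rn$.

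Regularity is automatic where $z\ne0$, and at the point $x=y=z=0$. At any other point of the plane $z=0$, the value of $(B-w,\ I|_{W_1})$ is an arbitrary $n\times(n+2)$ matrix. It fails to be surjective in codimension $3$. Since the plane has dimension $2$, the map $\beta$ is everywhere surjective for a general datum of this family. The same count applies to $\alpha$.

Orbits have dimension at most $n^2$. So the moduli space has a component of dimension at least $n^2+2rn$, which exceeds $4rn$ when $n>2r$.

On the other hand, the direct sum of a 't Hooft instanton and $\mathcal O^{\oplus(r-2)}$ has $H^2(\mathcal End)=0$; see [HL, §1.3]. It lies on a component of the expected dimension $4rn$. ∎
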